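\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{tikz}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Weak $\eps$-nets for convex polygons]{Weak $\eps$-nets of linear size for convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite planar set in convex position has a weak $\eps$-net of size $O(1/\eps)$. This is optimal, and removes the inverse Ackermann factor from a bound of Alon, Kaplan, Nivasch, Sharir, and Smorodinsky.
\end{abstract}

\maketitle

\section{Introduction}

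Fix a finite set $X \subset \R^2$ and a number $0 < \eps \le 1$. A set $N \subset \R^2$ is a \emph{weak $\eps$-net} for $X$ if it meets every convex set that contains at least $\eps|X|$ points of $X$. The notion goes back to Haussler and Welzl~\cite{hw}. Alon, B\'ar\'any, F\"uredi, and Kleitman~\cite{abfk} discovered that $O(\eps^{-2})$ points always suffice, however large $X$ is, and Rubin~\cite{rubin} lowered the exponent to $3/2+\gamma$ for every $\gamma>0$. Cutting a large set in general position by parallel lines shows that about $1/\eps$ points are needed. This trivial bound is not always attained, since Bukh, Matou\v{s}ek, and Nivasch~\cite{bmn} found planar sets that require $\Omega(\frac1\eps\log\frac1\eps)$ points. A basic special case is that of a set in \emph{convex position}, i.e., the vertex set of a convex polygon.

For such sets, Chazelle, Edelsbrunner, Grigni, Guibas, Sharir, and Welzl~\cite{ceggsw} built nets of size $O(\frac1\eps\log^{1.59}\frac1\eps)$. They also obtained $O(1/\eps)$ when the points are spread uniformly on a circle. In 2008, Alon, Kaplan, Nivasch, Sharir, and Smorodinsky~\cite{aknss} reached $O\bigl(\frac1\eps\alpha(\frac1\eps)\bigr)$ for all convex polygons, where $\alpha$ is the inverse Ackermann function. To our knowledge this has remained the best bound, and it has been open whether some convex polygons need nets of superlinear size. We show that none do.

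\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, for every $0 < \eps \le 1$, every finite planar set in convex position has a weak $\eps$-net with at most $C/\eps$ points.
\end{theorem}

The theorem can be restated without $\eps$. Cut a convex curve into $n$ pieces in an arbitrary way. We prove that $O(n)$ points pierce all inscribed polygons that have vertices in $k$ different pieces, where $k$ is an absolute constant. The nets of~\cite{aknss} are obtained from the order of the pieces alone, by a reduction to a problem about stabbing chains of intervals with triples of integers. The same paper shows that this combinatorial problem needs a superlinear number of triples for every fixed $k$. We therefore have to exploit the shape of the curve.

The way in which we do so has some resemblance to the work of Skomra and Thomass\'e~\cite{st} on convex subsets of Minkowski sums. They shrink and flatten convex chains by diagonal linear maps, until only the position and the direction of a chain matter, and they use the fact that a flat chain is still a convex chain after a rotation. In~\cite{st} this mechanism serves to assemble a polygon from pieces of very different scales. Here we take a polygon apart. Every large inscribed polygon contains a smaller one whose pieces have very different widths and very different ranges of slopes. If these pieces become flat, then we rotate them into a position in which the polygon is easy to pierce. The proof does not depend on any statement of~\cite{st}, and Ramsey's theorem is its only external ingredient.

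Theorem~\ref{th:main} also sets the plane apart from higher dimensions. For every $d \ge 3$, there are sets that lie on a convex curve in $\R^d$ (a curve meeting each hyperplane at most $d$ times) and need weak $\eps$-nets of superlinear size~\cite{bmn}.

\section{Proof of the main theorem}

A convex polygon splits into a lower and an upper chain, and the two can be treated separately. It is convenient to replace a chain by a smooth curve, and to record the places where this curve is cut.

\begin{definition}
An \emph{arc} is the graph $\Gamma$ of a strictly convex, continuously differentiable function $F$ on a compact interval. Its points are ordered from left to right. For $p \in \Gamma$, we write $x(p)$ and $y(p)$ for the coordinates of $p$, and $s(p) \coloneqq F'(x(p))$ for the slope at $p$.

A \emph{marked arc} is a pair $(\Gamma,M)$, where $M \subset \Gamma$ is a finite set of \emph{marks}. We let $\nu(p)$ be the number of marks to the left of $p$. A \emph{polygon} of $(\Gamma,M)$ is a sequence $p_1 < \dots < p_k$ of points of $\Gamma \setminus M$, called its vertices, with at least one mark between any two of them. A set \emph{pierces} the polygon if it meets the convex hull of the vertices.
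\end{definition}

A subsequence of a polygon is again a polygon, and a set that pierces the subsequence pierces the whole polygon. The next observation is a form of the crossing chords argument used in~\cite{ceggsw,aknss}; see Figure~\ref{fig:chords}.

\begin{lemma}\label{le:chords}
For marks $a<b<c$, let $q(a,b,c)$ be the point of the segment $ac$ with abscissa $x(b)$. This point pierces every polygon with vertices $p_1<a<p_2<b<p_3<c<p_4$.
\end{lemma}
\begin{proof}
By convexity, the vertical line through $b$ meets the segment $p_2p_3$ below $q(a,b,c)$ and the segment $p_1p_4$ above it.
\end{proof}

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.85]
\fill[gray!20] (-3.6,3.24) -- (-1.4,0.49) -- (1.6,0.64) -- (3.7,3.4225) -- cycle;
\draw[thick,domain=-3.9:3.9,samples=60] plot (\x,{(\x)*(\x)/4});
\draw[dashed] (-2.8,1.96) -- (2.6,1.69);
\draw[dashed] (0.3,0.0225) -- (0.3,3.7);
\fill (-3.6,3.24) circle (0.08) node[left]{$p_1$};
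\fill (-1.4,0.49) circle (0.08) node[below left]{$p_2$};
\fill (1.6,0.64) circle (0.08) node[below right]{$p_3$};
\fill (3.7,3.4225) circle (0.08) node[right]{$p_4$};
\draw[fill=white] (-2.8,1.96) circle (0.08) node[left]{$a$};
\draw[fill=white] (0.3,0.0225) circle (0.08) node[below]{$b$};
\draw[fill=white] (2.6,1.69) circle (0.08) node[right]{$c$};
\fill (0.3,1.805) circle (0.08) node[above right]{$q(a,b,c)$};
\end{tikzpicture}
\caption{The point defined by three marks.}\label{fig:chords}
\end{figure}

Here is the plan of the argument. The map $(x,y) \mapsto (\lambda x, \lambda\mu y)$ multiplies the width of an arc by $\lambda$ and its range of slopes by $\mu$, so these are two independent scales. The number of marks on the arc is a third one. By passing to a subsequence, we may suppose that each of the three scales either grows quickly or decays quickly from one side of the polygon to the next. Up to a reflection, the number of marks grows.

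If widths and slope ranges grow as well, then the beginning of the polygon looks like a point with a direction when it is seen from the later vertices. To pierce the polygon it is then enough to guess one width and one slope range up to constant factors, and we show that $2n$ guesses cover all polygons of an arc with $n$ marks. If the slope ranges decay, then the polygon flattens out along some direction. After we make this direction vertical, the slope ranges grow again. If the widths decay, then the polygon accumulates at a vertical line, and the widths grow again after we send this line to infinity. The difficulty is that the direction and the line depend on the polygon. The main step (Lemma~\ref{le:limits}) shows that they can be taken from a list fixed in advance, and that the smaller problems attached to the members of this list have at most $n$ marks altogether.

We now turn to the details. An increasing sequence of reals $t_1<\dots<t_k$ \emph{accelerates} if $t_c-t_b \ge 40(t_b-t_a)$ for all $a<b<c$. It \emph{decelerates} if $t_b-t_a \ge 40(t_c-t_b)$ for all $a<b<c$. A polygon accelerates or decelerates \emph{in} a function $f$ if the sequence $f(p_1),\dots,f(p_k)$ does. Both properties pass to subsequences.

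A \emph{dyadic interval} is an interval $[i2^{-j},(i+1)2^{-j}) \subset [0,1)$ with $i,j$ nonnegative integers. It is the union of two dyadic intervals, its left and right \emph{halves}. For $0 \le t<t'<1$, let $J(t,t')$ be the smallest dyadic interval containing $t$ and $t'$. Thus $t$ is in its left half and $t'$ is in its right half. Extracting quickly growing subsequences is a standard use of Ramsey's theorem; it is combined with projective changes of variable by Bukh and Matou\v{s}ek~\cite{bm}. We need a version that also controls dyadic intervals.

\begin{lemma}\label{le:ramsey}
For every $k$ there is $k'$ such that every increasing sequence of $k'$ numbers in $[0,1)$ has a subsequence $t_1<\dots<t_k$ of one of two types:
\begin{enumerate}
\item[(i)] it accelerates, and $J(t_a,t_b)=J(t_1,t_b)$ for all $a<b$;
\item[(ii)] it decelerates, and $J(t_a,t_b)=J(t_a,t_k)$ for all $a<b$.
\end{enumerate}
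\end{lemma}
\begin{proof}
We may assume $k \ge 4$. For $a<b<c$, the interval $J(t_a,t_c)$ equals $J(t_b,t_c)$ or $J(t_a,t_b)$, depending on which of its halves contains $t_b$. Color the triple by this alternative and by whether $t_c-t_b \ge t_b-t_a$. Ramsey's theorem gives a monochromatic subsequence of length $6k$. If the inequality holds on it, then the distance to its first term at least doubles at each step, so every sixth term forms an accelerating sequence. If the inequality fails, then we symmetrically obtain a decelerating sequence. It remains to exclude the two mixed cases.

Suppose that the resulting sequence accelerates and that $J(t_a,t_c)=J(t_a,t_b)$ for all triples. The midpoints $m$ of $J(t_1,t_4)$ and $m'$ of $J(t_2,t_4)$ satisfy $t_1<m\le t_2<m'\le t_3$, and the second interval lies in the right half of the first. Hence
\[
t_3-t_1 > m'-m \ge \tfrac12|J(t_2,t_4)| > t_4-t_3 \, ,
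\]
a contradiction. Suppose instead that the sequence decelerates and that $J(t_a,t_c)=J(t_b,t_c)$ for all triples. The midpoints $m$ of $J(t_1,t_3)$ and $m'$ of $J(t_1,t_4)$ satisfy $t_2<m\le t_3<m'\le t_4$, and the first interval lies in the left half of the second. Hence $t_4-t_2>m'-m \ge \frac12|J(t_1,t_3)|>t_2-t_1$, again a contradiction.
\end{proof}

By rescaling, every sufficiently long increasing sequence of reals has $k$ terms that accelerate or decelerate. Moreover, if the sequence in Lemma~\ref{le:ramsey} accelerates and $k\ge3$, then the subsequence must be of type (i). If it decelerates, then the subsequence must be of type (ii).

From now on, $(\Gamma,M)$ is an arbitrary marked arc and $n \coloneqq |M|$. A claim about \emph{long} polygons is a claim about those with at least $k$ vertices, for a suitable absolute constant $k$ that may change from one lemma to another. All constants in the notation $O(n)$ are absolute. If the marks are represented by distinct numbers in $[0,1)$, then we call a dyadic interval a \emph{fork} when both of its halves contain a mark. Forks are the branching nodes of a binary tree with $n$ leaves, so there are at most $n$ of them.

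The next two lemmas describe the situations in which we can write down piercing points directly. In their proofs we abbreviate $x(p_i)$, $y(p_i)$, $s(p_i)$ to $x_i$, $y_i$, $s_i$.

\begin{lemma}\label{le:growing}
The long polygons that accelerate in both $x$ and $s$ can be pierced by $2n$ points.
\end{lemma}
\begin{proof}
After an increasing affine change of the variable $x$, the domain of $F$ lies in $[0,1)$. We represent the marks by their abscissas. For a dyadic interval $J$, let $r(J)$ be its right endpoint. For a fork $J$, let $J^+$ be the smallest fork that has $J$ in its left half. Whenever $J^+$ exists and both $r(J)$ and $r(J^+)$ are in the domain of $F$, we consider the interval of slopes
\[
S_J \coloneqq \bigl[F'(r(J)),\,F'(r(J^+))\bigr] \, .
\]
Let $\sigma_J$ be the largest number of the form $2^j$, $j \in \mathbb{Z}$, that has an odd multiple in $S_J$. Our set consists of the points
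\begin{equation}\label{eq:points}
\bigl(r(J),\ F(r(J)) + 8|J|\tau\bigr) \, , \qquad \tau \in \{|S_J|,\sigma_J\} \, .
\end{equation}

Take a long polygon as in the statement. By Lemma~\ref{le:ramsey}, it has vertices $p_1<\dots<p_{10}$ whose abscissas are of type (i). Put $J_b \coloneqq J(x_1,x_b)$ for $b \ge 2$. The interval $J_b$ lies in the left half of $J_{b+1}$, so $r(J_b) \le x_{b+1}$. Let $\mathcal{C}$ be the family of forks that have $J_2$ in their left half. It is totally ordered by inclusion, and the member that follows $J$ is $J^+$.

For $2 \le b \le 7$, a mark between $p_{b+1}$ and $p_{b+2}$ lies in $J_{b+2}$ and to the right of $J_b$. Since $J_2$ also contains a mark, the smallest dyadic interval containing $J_b$ and the former mark belongs to $\mathcal{C}$. Its right endpoint is in $(x_{b+1},x_{b+3}]$. Taking $b=2$ and $b=5$, we see that $\mathcal{C}$ has a member with right endpoint at most $x_5$, and a member with right endpoint in $(x_6,x_8]$.

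Choose a power of two $\sigma$ with $(s_6-s_5)/4<\sigma\le(s_6-s_5)/2$, and an odd multiple $\zeta$ of $\sigma$ in $(s_5,s_6]$. Let $\xi \in (x_5,x_6]$ be the point with $F'(\xi)=\zeta$, and let $J$ be the largest member of $\mathcal{C}$ with $r(J)<\xi$. Then $J^+$ exists and $x_1<r(J)<\xi \le r(J^+) \le x_8$. In particular, $\zeta \in S_J \subset [s_1,s_8]$. If $|S_J| \ge \sigma$, then we set $\tau \coloneqq |S_J|$. Otherwise $\zeta$ is the only multiple of $\sigma$ in $S_J$, so that $\sigma_J=\sigma$, and we set $\tau \coloneqq \sigma_J$. As $s_6-s_5 \ge (s_6-s_1)/2$, both cases give
\[
(s_6-s_1)/8 \le \tau \le s_8-s_1 \, .
\]

We claim that the corresponding point~\eqref{eq:points} pierces the polygon. Write $r \coloneqq r(J)$. Since $x_1$ is in the left half of $J$ and $r<x_6$, we have
\[
|J|/2 \le r-x_1 \le |J| \qquad\text{and}\qquad s_1 \le \frac{F(r)-y_1}{r-x_1} \le s_6 \, .
\]
The segment $p_1p_6$ has slope at most $s_6$. Hence its ordinate at $r$ is at most $F(r)+(r-x_1)(s_6-s_1) \le F(r)+8|J|\tau$. On the other hand, $x_{10}-x_9 \ge (x_{10}-x_1)/2$, so the segment $p_1p_{10}$ has slope at least
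\[
s_1+\tfrac12(s_9-s_1) \ge s_1+20(s_8-s_1) \ge s_6+19\tau \, .
\]
Its ordinate at $r$ is therefore at least $F(r)+19(r-x_1)\tau \ge F(r)+8|J|\tau$. Our point lies between the two segments, which proves the claim.
\end{proof}

\begin{lemma}\label{le:corner}
Suppose that $s<0$ on $\Gamma$. The long polygons that accelerate in $x$ and decelerate in $-y$ can be pierced by $n$ points.
\end{lemma}
\begin{proof}
For every two consecutive marks $m<m'$, take the point $(x(m'),y(m))$. Given five vertices $p_1<\dots<p_5$ of the polygon, let $q$ be the point defined by the two marks that surround $p_3$, as in Figure~\ref{fig:corner}. Its abscissa is in $(x_3,x_4)$ and its ordinate is in $(y_3,y_2)$, so it lies above the segment $p_3p_4$. The hypotheses give $x_4 \le (x_1+x_5)/2$ and $y_2 \le (y_1+y_5)/2$. Thus $q$ is to the left of and below the midpoint of the descending segment $p_1p_5$, and so it lies below this segment.
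\end{proof}

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=1.15,yscale=0.95]
\fill[gray!20] (0.5,4) -- (1,2) -- (1.6,1.25) -- (2.8,0.714) -- (7,0.286) -- cycle;
\draw[thick,domain=0.47:7.3,samples=150] plot (\x,{2/(\x)});
\draw[dashed] (1.25,1.6) -- (2.1,1.6) -- (2.1,0.952);
\fill (0.5,4) circle (0.06) node[left]{$p_1$};
\fill (1,2) circle (0.06) node[left]{$p_2$};
\fill (1.6,1.25) circle (0.06) node[below left]{$p_3$};
\fill (2.8,0.714) circle (0.06) node[below]{$p_4$};
\fill (7,0.286) circle (0.06) node[below]{$p_5$};
\draw[fill=white] (1.25,1.6) circle (0.06) node[left]{$m$};
\draw[fill=white] (2.1,0.952) circle (0.06) node[below]{$m'$};
\fill (2.1,1.6) circle (0.06) node[above right]{$q$};
\end{tikzpicture}
\caption{The point defined by two consecutive marks (not to scale).}\label{fig:corner}
\end{figure}

We come to the main step, which handles a decaying scale. Its proof splits the tree of dyadic intervals into paths according to the rounded logarithm of their weight. This is a variant of the heavy path decomposition used in data structures, see for instance~\cite{ht}.

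\begin{lemma}\label{le:limits}
For every $k \ge 1$ there is $k'$ with the following property. Let $f \colon \Gamma \to \R$ be continuous and strictly increasing. Then there are a set $N$ of $O(n)$ points and a finite list of triples $(\Gamma_i,M_i,z_i)$ such that:
\begin{enumerate}
\item[(a)] $\Gamma_i$ is a subarc of $\Gamma$ on which $f<z_i$, we have $M_i \subset M \cap \Gamma_i$, and $\sum_i |M_i| \le n$;
\item[(b)] if a polygon of $(\Gamma,M)$ with at least $k'$ vertices accelerates in $\nu$, decelerates in $f$, and is not pierced by $N$, then for some $i$ it has $k$ vertices that form a polygon of $(\Gamma_i,M_i)$ accelerating in $1/(z_i-f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale $f$ so that its values lie in $[0,1)$, and identify every point $p\in\Gamma$ with the number $f(p)$. A dyadic interval that contains $w \ge 1$ marks has \emph{rank} $\lfloor \log_2 w\rfloor$. At most one of its halves has the same rank. Therefore the intervals of rank $\rho$ split into maximal sequences in which every member after the first is a half of the previous one. We call these sequences \emph{runs}, and the largest member of a run its \emph{top}. The tops of the runs of rank $\rho$ are pairwise disjoint, so there are at most $n/2^{\rho}$ such runs. A run of positive rank is finite, because its members contain two distinct marks.

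\emph{The list.} Consider a run of positive rank. Each time it passes from a fork to the right half of this fork, we select one mark in the left half. If at least one mark is selected, then the run contributes a triple. The set $M_i$ consists of the selected marks. If $[e,e')$ is the smallest member of the run, then $z_i \coloneqq e'$ and $\Gamma_i \coloneqq \{p \in \Gamma \colon f(p) \le e\}$. Every fork belongs to a single run, so (a) holds.

\emph{The set $N$.} Number the marks $1,\dots,n$ from left to right. In the notation of Lemma~\ref{le:chords}, we put two kinds of points in $N$. The first kind are the points
\[
q(a,\ a+2^{h+1},\ a+2^t) \, , \qquad h \ge 0, \quad 2^h \mid a, \quad h+1<t\le 4h+5 \, ,
\]
whenever the three marks exist. Their number is at most $\sum_{h}(3h+4)n/2^h=O(n)$. For the second kind, we take each run of rank $\rho$ and look at the last $\lfloor 2^{\rho/4}\rfloor$ marks to the left of its top (or all of them, if there are fewer). We add $q(a,b,c)$ for every three of these marks. This gives at most $\sum_{\rho} 2^{3\rho/4}n/2^{\rho}=O(n)$ points.

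\emph{Proof of (b).} Put $\ell \coloneqq 12k$. By Lemma~\ref{le:ramsey}, if $k'$ is large enough, then the polygon has vertices $p_1<\dots<p_\ell$ that form a sequence of type (ii). For $a<\ell$, let $J_a \coloneqq J(p_a,p_\ell)$. The left half of $J_a$ contains $p_a$, while its right half contains all later vertices and all later intervals $J_b$. Denote by $u_1<u_2<u_3<u_4$ the values of $\nu$ at $p_1,p_{\ell-2},p_{\ell-1},p_\ell$, and put $\delta \coloneqq u_2-u_1$.

We first show that $u_4-u_1>4\delta^4$. Assume the opposite. Choose $h$ with $2^h \le \delta<2^{h+1}$, and a multiple $a$ of $2^h$ in $(u_1,u_2]$. Since the polygon accelerates in $\nu$, we have $u_2<a+2^{h+1} \le u_2+2\delta \le u_3$. Let $t$ be the least integer with $a+2^t>u_3$. Then $t>h+1$ and $a+2^t \le u_3+(u_3-a) \le u_4$. Moreover, $2^t \le u_4-u_1 \le 4\delta^4<2^{4h+6}$. The marks numbered $a$, $a+2^{h+1}$, $a+2^t$ thus separate our four vertices and define a point of the first kind. By Lemma~\ref{le:chords} this point pierces the polygon, a contradiction.

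It follows that $J_{\ell-2}$ contains at least $u_4-u_2>3\delta^4$ marks, so its rank $\rho$ satisfies $2^{\rho}>\delta^4$. In particular, $\rho>0$. Let $T$ be the top of its run. We next show that $T \supset J_4$. If not, then $T$ lies in the right half of $J_4$, so its left endpoint is in $(p_4,p_{\ell-2}]$. There are at most $\delta \le \lfloor 2^{\rho/4}\rfloor$ marks between $p_1$ and this endpoint, and three of them separate $p_1,p_2,p_3,p_4$. Hence a point of the second kind pierces the polygon, again a contradiction.

We conclude that all dyadic intervals between $J_4$ and $J_{\ell-2}$ belong to one run. Let $4 \le a \le \ell-4$. A mark between $p_a$ and $p_{a+1}$ lies in $J_a$ and to the left of $J_{a+2}$. So, on its way from $J_a$ to $J_{a+2}$, the run passes from some fork to its right half. The mark selected at this step also lies in $J_a$ and to the left of $J_{a+2}$, and therefore between $p_{a-1}$ and $p_{a+2}$. In particular, the run contributes a triple $(\Gamma_i,M_i,z_i)$. The vertices $p_1,\dots,p_{\ell-3}$ are to the left of $J_{\ell-2}$, so they belong to $\Gamma_i$. Consequently,
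\begin{equation}\label{eq:sub}
p_3,\ p_{15},\ p_{27},\ \dots,\ p_{12k-9}
\end{equation}
is a polygon of $(\Gamma_i,M_i)$ with $k$ vertices.

Finally, for $4 \le a \le \ell-4$, the vertex $p_{a-1}$ is to the left of $J_a$, whereas $p_{a+1}$ and $z_i$ are in the closure of the right half of $J_a$. This gives
\[
f(p_{a+1})-f(p_{a-1}) \ge |J_a|/2 \ge z_i-f(p_{a+1}) \, .
\]
In other words, the positive function $1/(z_i-f)$ at least doubles from $p_{a-1}$ to $p_{a+1}$. It is multiplied by at least $64$ at each step of~\eqref{eq:sub}, so this polygon accelerates in $1/(z_i-f)$.
\end{proof}

We use Lemma~\ref{le:limits} twice, first for the slope and then for the abscissa. In the first application, $z_i$ is the direction along which the polygon flattens out.

\begin{lemma}\label{le:rotation}
The long polygons that accelerate in both $\nu$ and $x$ can be pierced by $O(n)$ points.
\end{lemma}
\begin{proof}
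By Lemma~\ref{le:ramsey}, it is enough to treat those that accelerate in $s$ and those that decelerate in $s$. The former are covered by Lemma~\ref{le:growing}. For the latter, we apply Lemma~\ref{le:limits} with $f=s$. Since $\sum_i|M_i| \le n$, it remains to find, for every $i$, a set of $O(|M_i|)$ points that pierces the long polygons of $(\Gamma_i,M_i)$ accelerating in both $x$ and $1/(z_i-s)$.

Apply the shear $(x,y) \mapsto (x,\tilde{y})$, where $\tilde{y} \coloneqq y-z_ix$. It maps $\Gamma_i$ to an arc with slope $s-z_i<0$, along which $-\tilde{y}$ is strictly increasing. By Lemma~\ref{le:ramsey}, we need only consider polygons that decelerate or accelerate in $-\tilde{y}$. In the first case we use Lemma~\ref{le:corner}. In the second case we rotate by $90$ degrees, $(x,\tilde{y}) \mapsto (-\tilde{y},x)$. The rotated curve has abscissa $-\tilde{y}$ and slope $1/(z_i-s)$. This slope is continuous and strictly increasing, so the curve is again an arc. Our polygons accelerate in its abscissa and in its slope, and Lemma~\ref{le:growing} applies. Both maps are affine, so the piercing points can be carried back to the original plane.
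\end{proof}

\begin{lemma}\label{le:all}
All long polygons can be pierced by $O(n)$ points.
\end{lemma}
\begin{proof}
The reflection $(x,y) \mapsto (-x,y)$ maps marked arcs to marked arcs. It reverses the order of the vertices and replaces $\nu$ by $n-\nu$, so it exchanges acceleration and deceleration, both in $x$ and in $\nu$. By Lemma~\ref{le:ramsey}, and at the cost of a factor of two, we may thus restrict ourselves to polygons that accelerate in $\nu$ and either accelerate or decelerate in $x$. Lemma~\ref{le:rotation} covers those that accelerate in $x$. For the others, we apply Lemma~\ref{le:limits} with $f=x$. It remains to find, for every $i$, a set of $O(|M_i|)$ points that pierces the long polygons of $(\Gamma_i,M_i)$ decelerating in $x$ and accelerating in $1/(z_i-x)$.

Let $\nu_i(p)$ be the number of marks of $M_i$ to the left of $p$. Once more, we need only consider polygons that decelerate or accelerate in $\nu_i$. In the first case, they are covered by Lemma~\ref{le:rotation} applied to the reflection of $(\Gamma_i,M_i)$. In the second case, we use the projective map
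\[
\Phi(x,y) \coloneqq \Bigl(\frac{1}{z_i-x},\ \frac{y}{z_i-x}\Bigr) \, .
\]
It is a bijection from the half-plane $\{x<z_i\}$ onto the open right half-plane, and it maps segments to segments. The image of $\Gamma_i$ is the graph of $G(u) \coloneqq uF(z_i-1/u)$. At $u=1/(z_i-x)$ we have
\[
G'(u)=F(x)+(z_i-x)F'(x) \, .
\]
This is the ordinate at $z_i$ of the tangent to $\Gamma_i$ at $x$, which is continuous and strictly increasing in $x<z_i$. Hence $(\Phi(\Gamma_i),\Phi(M_i))$ is a marked arc. The images of our polygons accelerate in its abscissa and in its number of marks, so Lemma~\ref{le:rotation} pierces them with $O(|M_i|)$ points. We discard the points outside the open right half-plane and apply $\Phi^{-1}$ to the others.
\end{proof}

The passage from marked arcs to nets is now routine.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{le:all}, there are absolute constants $k \ge 2$ and $c \ge 1$ such that, on any arc with $n$ marks, $cn$ points pierce all polygons with at least $k$ vertices. Let $X$ be in convex position and put $b \coloneqq \lfloor \eps|X|/(2k)\rfloor$. If $b=0$, then $X$ itself is a net with fewer than $2k/\eps$ points. We may therefore assume that $b \ge 1$, which implies $b \ge \eps|X|/(4k)$.

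Choose coordinates in which the points of $X$ have distinct abscissas, and partition $X$ into its lower and upper chains. The lower chain lies on an arc: pick a strictly supporting nonvertical line at each of its points and join consecutive points by parabolic pieces tangent to these lines. The same holds for the upper chain after a reflection. Divide each chain into blocks of $b$ consecutive points, the last block possibly being smaller, and place a mark between any two consecutive blocks. The two arcs carry at most $|X|/b \le 4k/\eps$ marks in total. Let $N$ be the union of their piercing sets, so that $|N| \le 4kc/\eps$.

A convex set with at least $\eps|X|$ points of $X$ contains at least $\eps|X|/2 \ge kb$ points of one chain. It therefore contains points of $k$ different blocks of this chain. These points form a polygon of the corresponding marked arc, and their convex hull meets $N$. The theorem follows with $C \coloneqq 4kc$.
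\end{proof}

\section{Final remarks}

Several questions remain. The first concerns the constant in Theorem~\ref{th:main}. We apply Lemma~\ref{le:ramsey} several times in succession and made no attempt to economize, so our value of $C$ is enormous. It would be interesting to know the best value, or even to have one of moderate size. In the same spirit, one can ask for the smallest $k$ such that $O(n)$ points pierce all polygons with $k$ vertices on an arc with $n$ marks.

Secondly, the last proof applies to any set $X$ that is a union of $t$ sets in convex position. With $2t$ arcs and blocks of size $\lfloor \eps|X|/(2tk)\rfloor$, it gives a net of size $O(t/\eps)$. The lower bound of~\cite{bmn} shows that some dependence on $t$ is necessary, but we do not know how slowly it can grow.

Finally, the superlinear examples of~\cite{bmn} in dimension $d \ge 3$ lie on specially constructed convex curves. Our argument is planar, and it does not decide which convex curves in $\R^3$ have the property that all their finite subsets admit weak $\eps$-nets of size $O(1/\eps)$. The moment curve $(t,t^2,t^3)$ is a natural test case.

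\end{document}
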